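\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
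\newcommand{\LT}{\mathrm{LT}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\fs}{\mathrm{fs}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Hecke Eigenforms on the Supersingular Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buzzard proved that overconvergent modular forms of finite slope extend over the supersingular locus. We prove the converse: if an overconvergent eigenform of weight $k\ge 2$ extends, then it is a sum of a classical form and translates of forms of finite slope. In particular its Galois representation is de Rham or trianguline at $p$. We also determine all Hecke eigenforms of weight $k\ge2$ on the supersingular locus, and we treat Shimura curves over totally real fields. The main step is to show that the eigenforms of a single operator $T_\ell$ satisfy a differential equation, so that in fixed level and radius they form a finite-dimensional space.
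\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be a prime, let $N\ge5$ be prime to $p$, and put $C=\mathbb{C}_p$. Let $G=\GL_2(\QQ_p)$, with upper triangular Borel subgroup $B$. For an open subgroup $K\subset\GL_2(\ZZ_p)$, let $X_K$ be the compact modular curve of tame level $\Gamma_1(N)$ and level $K$ at $p$, viewed as a rigid space over $C$. Let $X_K^{\sss}$ be its supersingular locus. We consider
\[
M_k=\varinjlim_K H^0(X_K,\omega^k),\qquad M_k^{\sss}=\varinjlim_K H^0(X^{\sss}_K,\omega^k),
\]
and the space $M_k^\dagger$ of overconvergent forms of weight $k$ and arbitrary level at $p$. The first two spaces carry an action of $G$, and the third an action of $B$. The Hecke algebra $\TT$ away from $Np$ acts on all three. Fix a prime $\ell\nmid Np$.

By definition, an overconvergent form converges a little way into the supersingular locus. We say that it \emph{extends over the supersingular locus} if it has an analytic continuation to all of $X_K^{\sss}$ for some $K$. Buzzard \cite{Buz03} proved that forms of finite slope have this property. This is the basis of his modularity lifting theorem in weight one, and of Kassaei's proof of Coleman's classicality theorem \cite{Kas06}. Classical forms extend too, and so does every $B$-translate of a form that extends.

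Which eigenforms of infinite slope extend? Buzzard's argument inverts $U_p$, so it says nothing about them. The results in the opposite direction that we know of are those of Buzzard--Calegari \cite{BC06}, Calegari \cite{Cal08} and Ye \cite{Ye20}, by which a non-zero form of level $\Gamma_0(p)$ killed by $U_p$ cannot converge up to the radius $1/(p+1)$. No statement of that kind survives raising the level at $p$, since there are classical forms killed by $U_p$. We answer the question by showing that the examples above are the only ones.

\begin{thm}[Corollary \ref{corConverse}]\label{thmIntroConverse}
Let $k\ge2$, and let $f\in M_k^\dagger$ be a generalized eigenvector of $T_\ell$. Then $f$ extends over the supersingular locus if and only if
\[
f=f_0+b_1g_1+\dots+b_rg_r,
\]
where $f_0$ is classical, $b_i\in B$, and each $g_i\in M_k^\dagger$ has finite slope.
\end{thm}

\begin{rmk}
We assume nothing at $p$, and we use only one Hecke operator away from $p$. Some such hypothesis is needed: the forms that extend make up a space of uncountable dimension, and the sums in the theorem a space of countable dimension. On $q$-expansions, translation by $B$ amounts to substitutions $q\mapsto\zeta q^{p^j}$, with $\zeta$ a $p$-power root of unity, and to diamond operators.
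\end{rmk}

An overconvergent eigenform of weight $k\ge 2$ with irreducible Galois representation extends over the whole curve exactly when the representation is de Rham at $p$ (\cite{Pan22}, \cite{Pan26}, \cite{Jia23}). For the supersingular locus we obtain the following.

\begin{thm}[Corollary \ref{corGalois}, Proposition \ref{propGaloisConverse}]\label{thmIntroGalois}
Let $f\in M_k^\dagger$ be a $\TT$-eigenform with $k\ge2$. If $f$ extends over the supersingular locus, then its Galois representation $\rho_f$ is de Rham or trianguline at $p$.

Conversely, suppose that $\rho_f$ is de Rham or trianguline at $p$ and satisfies the residual hypothesis \textup{(H)} of Section \ref{secArith}. Then some overconvergent eigenform of weight $k$ with Galois representation $\rho_f$, possibly of another tame level, extends over the supersingular locus.
\end{thm}

Let us describe the proof. We forget the ordinary locus, and determine all Hecke eigenforms in $M_k^{\sss}$. Write $M_k^{\sss,\mathrm{fin}}$ for the sum of the generalized eigenspaces of $T_\ell$, and $(-)^{\fs}$ for the finite slope part. The diagonal torus acts on the latter, and a superscript $w$ denotes the twist of this action by the Weyl element.

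\begin{thm}[Corollary \ref{corConverse}]\label{thmIntroStructure}
For $k\ge2$ there is a $G\times\TT$-equivariant exact sequence
\[
0\to M_k\to M_k^{\sss,\mathrm{fin}}\to\Ind_B^G\big((M_k^{\dagger})^{\fs}/M_k^{\fs}\big)^w\to0 .
\]
In particular $M_k^{\sss,\mathrm{fin}}$ does not depend on $\ell$.
\end{thm}

A form on the supersingular locus has a polar part along each ordinary component. These components are indexed by $B\backslash G$, so the polar parts form an induced representation. The issue is to show that the unipotent radical of $B$ acts trivially on the Hecke eigenvectors in the inducing representation. If it did not, a single eigenvector would produce infinitely many independent eigenforms of one level. This is excluded by the following finiteness theorem. Here $X_K(v)$ is the usual strict neighborhood of the ordinary locus, with $0<v<1$.

\begin{thm}[Theorem \ref{thmFinite}]\label{thmIntroFinite}
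For every integer $k$, the eigenspaces of $T_\ell$ on $H^0(X_K^{\sss},\omega^k)$ and on $H^0(X_K(v),\omega^k)$ are finite-dimensional. The same holds for $v$-overconvergent forms of a $p$-adic weight.
\end{thm}

The statement is false for $v=0$, and no compact operator is available to prove it. Instead we restrict an eigenform to small discs in the Lubin--Tate tower. There the Hecke operator is a matrix over the Iwasawa algebra of the norm one quaternions, and this algebra acts by differential operators of infinite order. Elimination gives a non-zero scalar differential equation, which has finitely many independent solutions.

Theorem \ref{thmIntroFinite} has two further consequences (Corollary \ref{corRadius}). Every overconvergent $T_\ell$-eigenform is killed by a non-zero polynomial in $U_p$. Moreover, a $T_\ell$-eigenform of integer weight and level $\Gamma_0(p)$ that converges up to the radius $1/(p+1)$ has finite slope, and this radius is optimal.

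\begin{rmk}[Shimura curves]
Sections \ref{secPre}--\ref{secMain} use neither $q$-expansions nor the $p$-adic local Langlands correspondence, and we write them for Shimura curves over any totally real field. For those curves, and for powers of the canonical bundle, we obtain Theorem \ref{thmIntroFinite}, the ``only if'' part of Theorem \ref{thmIntroConverse}, and a form of Theorem \ref{thmIntroStructure}. In the last two, Eisenstein eigenvalues in weight $2$ are excluded. See Theorem \ref{thmMain}.
\end{rmk}

\begin{rmk}[Comparison with earlier work]
Restricting modular forms to supersingular orbits to obtain quaternionic forms goes back to Serre; see \cite{How22} for the $p$-adic version. The induced structure of the ordinary locus is standard, and is used for instance in \cite{Pan26}. The study of Iwasawa modules through $p$-adic differential operators is due to Ardakov and Wadsley \cite{AW13}. It was applied to automorphic multiplicities by Fu \cite{Fu24}, and to Gelfand--Kirillov dimensions of quaternionic representations in \cite{DPS23}. The Iwasawa algebra action on Lubin--Tate space was studied by Kohlhaase \cite{Koh13}. Lemma \ref{lemODE} is an elementary relative of Garnier's division theorem \cite{Gar95}.
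\end{rmk}

\subsection{Organization}
Section \ref{secPre} recalls the geometry of the supersingular and ordinary loci. Section \ref{secDiff} proves Theorem \ref{thmIntroFinite}. Section \ref{secMain} classifies the eigenforms on the supersingular locus. Section \ref{secArith} returns to modular curves and deduces the remaining statements above.

\subsection{Notations and conventions}
Rigid spaces and vector spaces are over $C$, and $|p|=1/p$. From now on $E$ is a finite extension of $\QQ_p$ inside $C$, with ring of integers $\cO$ and uniformizer $\varpi$, and $G=\GL_2(E)$. We write $B$ and $T$ for the upper triangular and diagonal subgroups, and
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad t=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For $s\in T$ put $s^w=wsw$. The identity coset of $B\backslash G$ is denoted by $\infty$. Induction is smooth and unnormalized.

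If $V$ is a smooth representation of $B$, then $U=\sum_{b\in\cO/\varpi}n(b)t$ acts on $V^{n(\cO)}$. A vector of $V^{n(\cO)}$ has \emph{finite slope} if it is killed by a polynomial in $U$ with non-zero constant term. These vectors form a subspace $V^{\fs}$. We let $T$ act on it as follows: $T(\cO)$ and the center act as they do on $V$, and $t$ acts by $U$. On modular forms, $U$ is $U_p$ up to normalization.

\section{Prerequisites}\label{secPre}
This section fixes the curves and collects the geometric facts that we need. Subsection \ref{subsecSetup} sets up notation. Subsection \ref{subsecUnif} describes the supersingular locus, and Subsection \ref{subsecPolar} defines polar parts along the ordinary locus.

\subsection{Setup}\label{subsecSetup}
Let $F$ be a totally real field, $\fp$ a place above $p$, and $E=F_\fp$. Let $\cB$ be a quaternion algebra over $F$ that is split at $\fp$ and at exactly one real place. We speak of the \emph{modular case} if $\cB=M_2(\QQ)$, and of the \emph{compact case} otherwise. Let $\GG$ be the group of finite adelic points of $\cB^\times$ away from $\fp$. Fix a sufficiently small open compact subgroup $K^\fp\subset\GG$; in the modular case we take level $\Gamma_1(N)$.

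For $K\subset\GL_2(\cO)$ open, let $X_K$ be the proper Shimura curve of level $K^\fp K$, as a rigid space over $C$. Put $X=X_{\GL_2(\cO)}$. Fix an integer $k$. In the compact case we require $k$ to be even, and $\omega^k$ means $(\Omega^1)^{\otimes k/2}$. We now drop $k$ from the notation for spaces of forms.

Fix a finite place $\fl\nmid p$ at which $\cB$ is split and $K^\fp$ has the factor $\GL_2(\cO_{F_\fl})$. Let $q$ be its norm and $\varpi_\fl$ a uniformizer. Let $T_\fl$, $Z$ and $\Delta$ be the double coset operators of
\[
\diag(\varpi_\fl,1),\qquad\diag(\varpi_\fl,\varpi_\fl),\qquad\diag(\varpi_\fl,\varpi_\fl^{-1}).
\]
They commute and satisfy
\begin{equation}\label{eqHecke}
T_\fl^2=Z(\Delta+q+1).
\end{equation}
In each fixed level some power of $Z$ is a non-zero scalar. For $a\in C$ and a Hecke module $V$, we write $V_a=\bigcup_m\ker(T_\fl-a)^m$.

The curve $X$ has good reduction, and every component of its reduction contains supersingular points (\cite{KM85}, \cite{Car86a}). The union of their residue discs is $X^{\sss}$. Each disc has a Lubin--Tate parameter $\tau$. For rational $v>0$ with $p^{-v}>|\varpi|$, let $X(v)$ be the complement in $X$ of the discs $|\tau|<p^{-v}$. Let $X_K^{\sss}$ and $X_K(v)$ be the preimages in $X_K$. They are stable under the Hecke correspondences away from $\fp$. Since $X_K\to X$ is finite flat, each has finitely many connected components, and every component of $X_K(v)$ or of $X_K$ meets $X_K^{\sss}$.

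\subsection{The supersingular locus}\label{subsecUnif}
Let $D$ be the totally definite quaternion algebra over $F$ that is ramified at $\fp$ and agrees with $\cB$ at the other finite places. A superscript $1$ denotes elements of reduced norm one. Let $\LT_K$ be the Lubin--Tate space of level $K$ for one-dimensional formal $\cO$-modules of height two, with quasi-isogenies of all heights allowed. We use three known facts.

\begin{enumerate}
\item[(S1)] There is a uniformization
\[
X_K^{\sss}\cong D^\times\backslash(\LT_K\times\GG/K^\fp),
\]
and each map $\LT_K\times\{g\}\to X_K$ is \'etale. It is compatible with $\omega^k$ and with the Hecke operators, those away from $\fp$ acting by right translation on $\GG$. See \cite{Car86a}, \cite{Car86b}, \cite[Chapter 6]{RZ96}. (Normalizations differ by characters of the reduced norm. We only use elements of norm one.)
\item[(S2)] There is an \'etale $D_\fp^\times$-equivariant period map $\pi:\LT_K\to\PP^1$. Here $D_\fp^\times$ acts on $\PP^1$ through an embedding in $\GL_2(E')$, with $E'/E$ quadratic, and $\omega^k\cong\pi^*\cO(-k)$ equivariantly for $D^1_\fp$. The action of $D_\fp^\times$ on $\LT_K$ is continuous; in particular every affinoid open has open stabilizer. See \cite{GH94}, \cite[\S2.3]{Far04}.
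\item[(S3)] If $K$ is a principal congruence subgroup, then $\SL_2(\cO)$ preserves each connected component of $\LT_K$ \cite{Str08}, and hence each connected component of $X_K^{\sss}$.
\end{enumerate}

In the modular case we also allow a $p$-adic weight $\kappa$, with $v$ small enough that the sheaf $\omega^\kappa$ of \cite{Pil13} is defined on $X(v)$. Its sections are the homogeneous functions of weight $\kappa$ on an open subset of the total space of $\omega$. This subset is a torsor under a group $\ZZ_p^\times(1+p^c\cO_C)$ to which $\kappa$ extends analytically. It depends functorially on the $p$-divisible group alone, so (S1) is compatible with $\omega^\kappa$ as well. Below, $\cL$ stands for $\omega^k$ or $\omega^\kappa$.

Let $\cA=C\langle z\rangle$, with the Gauss norm.

\begin{dfn}\label{dfnSmall}
A linear action of a uniform pro-$p$ group $H$ on $\cA$ is \emph{small} if it has the form
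\[
(hf)(z)=j_h(z)\,f(z+u_h(z)),
\]
where $h\mapsto j_h$ and $h\mapsto u_h$ are continuous maps $H\to\cA$ such that $|j_h-1|<1$, $|u_h|\le p^{-2}$, and $h\mapsto u_h(0)$ is injective.
\end{dfn}

\begin{lem}\label{lemDisc}
Every non-empty open subset of $\LT_K$ on which $\cL$ is defined contains a closed disc $\DD$ with the following property. There is a uniform open subgroup $H\subset D_\fp^1$ that preserves $\DD$, and whose action on $H^0(\DD,\cL)$ is small for some identification $H^0(\DD,\cL)\cong\cA$.
\end{lem}

\begin{proof}
Let $y$ be the standard coordinate on $\PP^1$. As $\pi$ is \'etale, it maps some closed disc $\DD$ in the given open set isomorphically onto a disc $|y-y_0|\le|\varrho|$. Let $e$ be the standard generator of $\cO(-1)$ on the affine line. If $\cL=\omega^\kappa$, we shrink $\DD$ and multiply $e$ by a constant, so that $e$ is a section over $\DD$ of the open subset defining $\omega^\kappa$. In every case $e$ trivializes $\cL$ on $\DD$.

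Every point of a disc is a center, so we may take $y_0$ algebraic of degree greater than $2$ over $E'$. A fixed point of a non-scalar element of $\GL_2(E')$ has degree at most $2$. Hence the stabilizer of $y_0$ in $D^1_\fp$ is $\{\pm1\}$.

By (S2), some uniform open subgroup $H$ preserves $\DD$. Put $z=(y-y_0)/\varrho$. The action of $h\in H$ has the required form, with $u_h=(h^{-1}y-y)/\varrho$. If $(c,d)$ is the bottom row of $h^{-1}$, then $j_h$ is the value of the weight character on $(cy+d)^{\pm1}$. Both depend continuously on $h$, and $u_1=0$, $j_1=1$. So the two estimates hold after shrinking $H$. Finally $H$ is torsion-free, so $h\mapsto u_h(0)$ is injective.
\end{proof}

\subsection{Polar parts}\label{subsecPolar}
Define $M$ and $M^{\sss}$ as in the introduction, and put $\mathcal{H}^1=\varinjlim_KH^1(X_K,\omega^k)$. These are smooth representations of $G$ whose $K$-invariants are the corresponding spaces of level $K$. In particular $M$ and $\mathcal H^1$ are admissible. Put also
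\[
\cR^+=\varinjlim_{K,\,v\to0}H^0(X_K(v),\omega^k),\qquad
\cR=\varinjlim_{K,\,v\to0}H^0(X_K(v)\cap X_K^{\sss},\omega^k).
\]
Restriction embeds $\cR^+$ in $\cR$, and we call $\cP=\cR/\cR^+$ the space of \emph{polar parts}. The $X_K(v)$ are cofinal among strict neighborhoods of the ordinary locus, so $G$ acts smoothly on these spaces. The Mayer--Vietoris sequences of the admissible coverings $X_K=X_K^{\sss}\cup X_K(v)$ give an exact sequence
\begin{equation}\label{eqMV}
0\to M\to M^{\sss}\to\cP\to\mathcal H^1,
\end{equation}
equivariant for $G$ and for the Hecke operators away from $\fp$.

At an ordinary point, the connected part of the $\fp$-divisible module has height one, and so defines a line in the rational Tate module. At a cusp one uses the multiplicative part of the Tate curve. The position of this line relative to the level structure is a locally constant map from the ordinary locus of $X_K$ to $B\backslash G/K$, compatible with the action of $G$ on the tower. Idempotents overconverge, so for $v$ small in terms of $K$ we get
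\[
X_K(v)=\coprod_{x\in B\backslash G/K}X_K(v)_x .
\]
Thus the algebra $C^\infty(B\backslash G)$ of locally constant functions acts on $\cR^+$, $\cR$ and $\cP$. This action is compatible with $G$ and commutes with the Hecke operators away from $\fp$.

For a smooth $G$-equivariant $C^\infty(B\backslash G)$-module $V$, let $V_\infty$ be its stalk at $\infty$. It is a smooth representation of $B$, it is exact in $V$, and by \cite[\S2.23]{BZ76}
\begin{equation}\label{eqInd}
V\cong\Ind_B^GV_\infty .
\end{equation}
The space of overconvergent forms is
\[
M^\dagger=\cR^+_\infty=\varinjlim_{K,v}H^0(X_K(v)_\infty,\omega^k)\subset\cR_\infty .
\]
In the modular case this is the definition used in \cite{Pan22}.

\begin{lem}\label{lemUnique}
The restriction map $M^{\sss}\to\cR_\infty$ is injective.
\end{lem}

\begin{proof}
Let $K$ be a principal congruence subgroup and $W$ a connected component of $X_K^{\sss}$. It surjects onto a residue disc, so it meets some $X_K(v)_x$. The group $\SL_2(\cO)$ preserves $W$ by (S3), and permutes the $X_K(v)_x$ transitively. So $W$ meets $X_K(v)_\infty$. The lemma follows from the identity principle on the smooth connected curve $W$.
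\end{proof}

\begin{dfn}
Put $M^{\ext}=M^{\sss}\cap M^\dagger$ inside $\cR_\infty$. This is the space of overconvergent forms that \emph{extend over the supersingular locus}. Equivalently, $M^{\ext}$ is the kernel of $M^{\sss}\to\cP_\infty$.
\end{dfn}

\section{Hecke operators and differential operators}\label{secDiff}
In this section we prove the finiteness theorem. Subsection \ref{subsecODE} bounds the number of solutions of a differential equation of infinite order. Subsection \ref{subsecIw} attaches such an equation to a non-zero measure. Subsection \ref{subsecTree} finds a measure that kills the Hecke eigenvectors, and Subsection \ref{subsecFinite} concludes.

\subsection{Differential operators of infinite order}\label{subsecODE}
Let $\mathcal K$ be the completion of $\Frac\cA$ for the Gauss norm. The derivation $\partial=d/dz$ extends to $\mathcal K$ and satisfies $|\partial f|\le|f|$. Put $R=p^{1/2}$. Let $\cD$ be the space of formal series
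\[
P=\sum_{n\ge0}c_n\partial^n,\qquad c_n\in\mathcal K,\quad|c_n|R^n\to0 .
\]
Each such series acts on $\mathcal K$. Put $\|P\|=\max_n|c_n|R^n$. For $P\ne0$, let $d(P)$ be the largest $n$ at which the maximum is attained.

\begin{lem}\label{lemODE}
If $P\in\cD$ is non-zero, its kernel in $\Frac\cA$ has dimension at most $d(P)$ over $C$.
\end{lem}

\begin{proof}
We use induction on $d(P)$. Suppose that $f\ne0$ is in the kernel. By the Leibniz rule, $P(fu)=P_f(u)$, where
\[
P_f=\sum_mb_m\partial^m,\qquad b_m=\sum_{n\ge m}\binom nmc_n\,\partial^{n-m}f .
\]
We have
\[
|b_m-c_mf|\,R^m\le R^{-1}|f|\max_{n>m}|c_n|R^n .
\]
So $P_f\in\cD$ and $\|P_f-fP\|<\|fP\|$, which gives $d(P_f)=d(P)$. Now $b_0=Pf=0$. This forces $d(P)\ge1$, and so settles the case $d(P)=0$.

The operator $P'=\sum_mb_{m+1}\partial^m$ has $d(P')=d(P)-1$. The map $u\mapsto\partial(u/f)$ sends the kernel of $P$ in $\Frac\cA$ to that of $P'$, and its own kernel is $Cf$. The induction hypothesis finishes the proof.
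\end{proof}

\subsection{The Iwasawa algebra}\label{subsecIw}
Fix a small action of $H$ on $\cA$. Let $\Lambda=\ZZ_p[[H]]$, which is a left and right Noetherian domain \cite[Chapter 7]{DDMS99}. The ring $\Lambda_C=\Lambda\otimes_{\ZZ_p}C$ embeds in the ring of bounded $C$-valued measures on $H$. It acts on $\cA$ by integration, extending the action of $H$.

\begin{prop}\label{propMeasure}
Every non-zero $\mu\in\Lambda_C$ has finite-dimensional kernel on $\cA$.
\end{prop}

\begin{proof}
By Taylor's formula, $\mu$ acts as
\[
P_\mu=\sum_nc_n\partial^n,\qquad c_n=\frac1{n!}\int_Hj_hu_h^n\,d\mu(h)\in\cA .
\]
Since $|n!|\ge p^{-n}$, we have $|c_n|\le\|\mu\|p^{-n}$. Hence $P_\mu\in\cD$. By Lemma \ref{lemODE} it is enough to show that $P_\mu\ne0$.

Suppose that $c_n(0)=0$ for all $n$. Then $\mu$ kills the function $h\mapsto j_h(0)Q(u_h(0))$ for every polynomial $Q$. The map $h\mapsto u_h(0)$ is a homeomorphism of $H$ onto a compact subset of $C$. By Kaplansky's theorem \cite{Kap50}, polynomials are dense in the continuous $C$-valued functions on such a set. As $|j_h(0)|=1$, the measure $\mu$ kills every continuous function on $H$. This contradicts $\mu\ne0$.
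\end{proof}

\subsection{Hecke operators on a tree}\label{subsecTree}
Let $\cT$ be the $(q+1)$-regular tree and $\cT^+$ one of its two parity classes of vertices. Let $\Gamma$ be an abstract subgroup of $H$. Suppose that $\Gamma$ acts freely on $\cT$, preserves $\cT^+$, and has finitely many orbits of vertices. For a $\Gamma$-module $V$, let $\cF(V)$ be the group of $\Gamma$-equivariant maps $\Phi:\cT^+\to V$. It carries the operator
\[
(\Delta\Phi)(x)=\sum_{\mathrm{dist}(x,x')=2}\Phi(x').
\]
Evaluation at representatives of the $r$ orbits in $\cT^+$ identifies $\cF(V)$ with the column vectors $V^r$. Then $\Delta$ is left multiplication by a matrix $A\in M_r(\ZZ[\Gamma])\subset M_r(\Lambda)$ that does not depend on $V$.

\begin{lem}\label{lemInvertible}
For every non-zero $Q\in\ZZ_p[Y]$, the matrix $Q(A)$ is invertible over the skew field of fractions of $\Lambda$.
\end{lem}

\begin{proof}
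We have to show that the right $\Lambda$-module $L=\Lambda^r/Q(A)\Lambda^r$ has rank zero. Put $H_n=H^{p^n}$. By Harris's theorem (\cite{Har79}; see \cite[Theorem 2.1]{BLLS14}),
\[
\operatorname{rank}_\Lambda L=\lim_{n\to\infty}\frac{\dim_{\QQ_p}(L_{H_n}\otimes\QQ_p)}{[H:H_n]} .
\]
The space $L_{H_n}\otimes\QQ_p$ is the cokernel of $Q(\Delta)$ on $\cF(\QQ_p[H/H_n])$. The latter is the space of functions on one parity class of vertices of the finite bipartite graph
\[
\mathcal G_n=\Gamma\backslash(\cT\times H/H_n).
\]
This graph has $2r[H:H_n]$ vertices. If $J_n$ is its adjacency matrix, then $\Delta$ is the restriction of $J_n^2-q-1$. So the dimension of the cokernel is at most the number of eigenvalues of $J_n$, with multiplicity, that are roots of $Q(Y^2-q-1)$.

Each connected component of $\mathcal G_n$ is isomorphic to $(\Gamma\cap H_n)\backslash\cT$. The subgroups $\Gamma\cap H_n$ are normal in $\Gamma$ and decrease to the trivial group. Since $\Gamma$ has only finitely many conjugacy classes of bounded translation length, the girth of $\mathcal G_n$ tends to infinity. By McKay's theorem \cite{McK81}, the normalized spectral measures of the $J_n$ then converge weakly to the Kesten--McKay measure, which has no atoms. Hence the proportion of eigenvalues in any fixed finite set tends to zero. The limit above is therefore zero.
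\end{proof}

\begin{prop}\label{propTree}
For every $a\in C$, the kernel of $\Delta-a$ on $\cF(\cA)$ is finite-dimensional.
\end{prop}

\begin{proof}
We claim that there are $A'\in M_r(\Lambda_C)$ and a non-zero $\mu\in\Lambda_C$ with
\begin{equation}\label{eqElim}
A'(A-a)=\mu\cdot1_r .
\end{equation}
Granting this, $\mu$ kills each coordinate of each vector in the kernel, and Proposition \ref{propMeasure} applies.

Suppose first that $a$ is algebraic over $\QQ_p$. Choose a non-zero $Q\in\ZZ_p[Y]$ with $Q(a)=0$. By Lemma \ref{lemInvertible} and the Ore condition, there is a non-zero $\mu\in\Lambda$ such that $A''=\mu Q(A)^{-1}$ has entries in $\Lambda$. Write $Q(Y)=Q_1(Y)(Y-a)$. Then \eqref{eqElim} holds with $A'=A''Q_1(A)$.

Suppose now that $a$ is transcendental over $\QQ_p$. The polynomial ring $\Lambda[Y]$ is a Noetherian domain. Leading coefficients show that $A-Y$ is injective on $\Lambda[Y]^r$, so it is invertible over the skew field of fractions. As before we get $A'(Y)(A-Y)=\mu(Y)\cdot1_r$, with $A'(Y)\in M_r(\Lambda[Y])$ and $0\ne\mu(Y)\in\Lambda[Y]$. The powers of $a$ are linearly independent over $\QQ_p$, so $\mu(a)\ne0$ in $\Lambda_C$. Setting $Y=a$ gives \eqref{eqElim}.
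\end{proof}

\subsection{Finiteness of eigenspaces}\label{subsecFinite}

\begin{thm}\label{thmFinite}
Let $(W,\cL)$ be $(X_K^{\sss},\omega^k)$, or $(X_K(v),\omega^k)$, or in the modular case $(X(v),\omega^\kappa)$. Then every non-zero polynomial in $T_\fl$ has finite-dimensional kernel on $H^0(W,\cL)$.
\end{thm}

\begin{proof}
It is enough to treat $T_\fl-a$. Its kernel is the sum of finitely many eigenspaces of $Z$, with non-zero eigenvalues. By \eqref{eqHecke}, each of these lies in an eigenspace of $\Delta$. So let $V\subset H^0(W,\cL)$ be an eigenspace of $\Delta$. As $W$ has finitely many connected components, it suffices to show that $V$ has finite-dimensional image in $H^0(W_0,\cL)$ for each component $W_0$.

The preimage of $W$ under the uniformization (S1) has the form $\widetilde W\times\GG/K^\fp$, with $\widetilde W\subset\LT_K$ open. Since $W_0$ meets $X_K^{\sss}$, we can choose $g\in\GG$ and a disc $\DD\subset\widetilde W$, with a group $H$ as in Lemma \ref{lemDisc}, such that $\DD\times\{g\}$ maps into $W_0$.

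Let $\Gamma$ be the group of $\gamma\in D^1$ that lie in $H$ at $\fp$ and in $gK^\fp g^{-1}$ at the finite places other than $\fp$ and $\fl$. Since $D$ is totally definite, $\Gamma$ is discrete and cocompact in $\SL_2(F_\fl)$. It embeds in $H$, so it is torsion-free. Therefore it acts on the Bruhat--Tits tree $\cT$ of $\SL_2(F_\fl)$ as required in Subsection \ref{subsecTree}.

The $\SL_2(F_\fl)$-orbit of $gK^\fp$ in $\GG/K^\fp$ is the set of lattices in $F_\fl^2$ of a given covolume. It is thus a parity class $\cT^+$, and the Hecke operator $\Delta$ sums over the vertices at distance two. Pulling sections back to $\DD\times\cT^+$ gives a $\Delta$-equivariant map
\[
H^0(W,\cL)\to\cF(\cA).
\]
By Proposition \ref{propTree}, the image of $V$ is finite-dimensional. A section in the kernel vanishes on a non-empty open subset of $W_0$, and hence on $W_0$. This proves the theorem.
\end{proof}

\section{Proof of the main theorem}\label{secMain}
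We now classify the eigenforms on the supersingular locus, in the modular and the compact case at once.

\subsection{Strategy of the proof}
Theorem \ref{thmFinite} says that the Hecke eigenspaces in $M^{\sss}$ are admissible representations of $G$. By \eqref{eqMV}, so are those in $\cP$. The latter are induced from $B$, and an induced representation can only be admissible if it is induced from the torus. This is carried out in Subsection \ref{subsecTorus}.

The forms in $M^{\ext}$ correspond to the functions in this principal series that are supported on the open cell. The characteristic function of $\cO$ has finite slope, and its $B$-translates span the functions on the open cell. In Subsection \ref{subsecClass} we lift it to a modular form.

\subsection{Polar parts of eigenforms}\label{subsecTorus}

\begin{lem}\label{lemBorel}
Let $\sigma$ be a smooth representation of $B$ such that $\Ind_B^G\sigma$ is admissible. Then $n(E)$ acts trivially on $\sigma$, and $\sigma$ is a union of finite-dimensional representations of $T$.
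\end{lem}

\begin{proof}
For $K\subset G$ open compact, the $K$-invariant functions supported on $BK$ form a copy of $\sigma^{B\cap K}$. So every open compact subgroup of $B$ has finite-dimensional invariants in $\sigma$.

Let $\xi\in\sigma$. It is fixed by $B_m=T_0\,n(\varpi^m\cO)$ for some open $T_0\subset T(\cO)$ and some $m$. For $i\ge0$, the group $B_{m-i}=t^{-i}B_mt^i$ contains $B_m$ and is conjugate to it. So $\sigma^{B_{m-i}}\subset\sigma^{B_m}$, and the two spaces have the same finite dimension. They are therefore equal, and $\xi$ is fixed by $n(E)$. It follows that $\sigma$ is the union of the finite-dimensional $T$-stable subspaces $\sigma^{T_0}$.
\end{proof}

For $a\in C$, the space $\cP_a$ is a $C^\infty(B\backslash G)$-submodule of $\cP$. Let $\sigma_a$ be its stalk at $\infty$.

\begin{prop}\label{propPrincipal}
The group $n(E)$ acts trivially on $\sigma_a$, and $\sigma_a$ is a union of finite-dimensional representations of $T$. There is a Hecke-equivariant exact sequence of representations of $G$
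\[
0\to M_a\to M_a^{\sss}\to\Ind_B^G\sigma_a\to\mathcal H^1_a .
\]
\end{prop}

\begin{proof}
Fix $m$, and write $V[m]$ for the kernel of $(T_\fl-a)^m$ on $V$. Take $K$-invariants in \eqref{eqMV} and apply the snake lemma. This gives
\[
\dim\cP^K[m]\le\dim(M^{\sss})^K[m]+\dim M^K+\dim(\mathcal H^1)^K .
\]
The right side is finite by Theorem \ref{thmFinite}, so $\cP[m]$ is admissible. By \eqref{eqInd} it is induced from its stalk, to which Lemma \ref{lemBorel} applies. Taking the union over $m$ proves the assertions on $\sigma_a$, and $\cP_a\cong\Ind_B^G\sigma_a$.

It remains to check exactness at $\cP_a$. An element of $\cP_a$ that dies in $\mathcal H^1$ has a preimage $s\in M^{\sss}$, and $(T_\fl-a)^ms\in M$ for some $m$. As $T_\fl$ acts locally finitely on $M$, the form $s$ is a sum of generalized eigenvectors. Its component in $M^{\sss}_a$ is again a preimage.
\end{proof}

We record a classicality criterion, valid in every weight.

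\begin{cor}
If $s\in M_a^{\sss}$ generates a supercuspidal representation of $G$, then $s$ is classical.
\end{cor}

\begin{proof}
By Frobenius reciprocity, a representation with vanishing Jacquet module has no non-zero map to $\Ind_B^G\sigma_a$.
\end{proof}

\subsection{Classification}\label{subsecClass}
Call $a$ \emph{exceptional} if we are in the compact case, $k=2$, and $a/(q+1)$ is a root of unity.

\begin{thm}\label{thmMain}
Let $k\ge2$, and let $a\in C$ be non-exceptional.
\begin{enumerate}
\item The sequence $0\to M_a\to M_a^{\sss}\to\Ind_B^G\sigma_a\to0$ is exact.
\item There is an isomorphism $(M_a^{\ext})^{\fs}/M_a^{\fs}\cong\sigma_a^w$, equivariant for $T$ and for the Hecke operators away from $\fp$.
\item The space $M_a^{\ext}$ is spanned by $M_a$ and the $B$-translates of $(M_a^{\ext})^{\fs}$.
\item The space $M_a^{\sss}$ is spanned by $M_a$ and the $G$-translates of $(M_a^{\ext})^{\fs}$.
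\end{enumerate}
\end{thm}

\begin{proof}
By Serre duality, $\mathcal H^1=0$ unless $k=2$ and we are in the compact case. In that case $H^1(X_K,\Omega^1)$ is dual to the functions on $\pi_0(X_K)$, on which the adelic group acts through the reduced norm. So all eigenvalues of $T_\fl$ on it are exceptional. Thus $\mathcal H_a^1=0$, and (1) follows from Proposition \ref{propPrincipal}.

Let $I\subset\Ind_B^G\sigma_a$ be the subspace of functions vanishing at $\infty$. By the definition of $M^{\ext}$, we get an exact sequence of representations of $B$
\begin{equation}\label{eqExt}
0\to M_a\to M_a^{\ext}\to I\to0 .
\end{equation}
Evaluation at $wn(x)$ identifies $I$ with $C_c^\infty(E,\sigma_a)$. In this model
\[
(n(b)\phi)(x)=\phi(x+b),\qquad(s\phi)(x)=s^w\phi(s_2x/s_1)\quad\text{for }s=\diag(s_1,s_2).
\]
In particular, for $\phi$ invariant under $n(\cO)$,
\begin{equation}\label{eqU}
(U\phi)(x)=\sum_{b\in\cO/\varpi}t^w\phi\big((x+b)/\varpi\big).
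\end{equation}

For $\xi\in\sigma_a$, let $\phi_\xi$ be equal to $\xi$ on $\cO$ and to zero elsewhere. By \eqref{eqU}, $U\phi_\xi=\phi_{t^w\xi}$. Since $\xi$ lies in a finite-dimensional representation of $T$, the vector $\phi_\xi$ has finite slope. Conversely, let $\phi\in I^{\fs}$ be supported in $\varpi^{-m}\cO$ with $m\ge0$. By \eqref{eqU}, $U^i\phi$ is supported in $\cO$ for all $i\ge m$. As $\phi$ is a linear combination of these vectors, it is some $\phi_\xi$. Hence $\xi\mapsto\phi_\xi$ is an isomorphism $\sigma_a^w\cong I^{\fs}$.

We claim that $(M_a^{\ext})^{\fs}\to I^{\fs}$ is surjective. Lift $\phi_\xi$ to $g\in M_a^{\ext}$. After averaging, $g$ is fixed by $n(\cO)$. Some non-zero polynomial in $U$ sends $g$ into $M^{n(\cO)}$. Now $U$ acts locally finitely on $M^{n(\cO)}$. Indeed, every vector there is fixed by the subgroup of matrices in $\GL_2(\cO)$ that are upper unipotent modulo $\varpi^m$, for some $m\ge1$, and $U$ preserves the finite-dimensional space of invariants of this group. So $C[U]g$ is finite-dimensional. Write $g=g'+g''$, where $g'$ has finite slope and $g''$ is killed by a power of $U$. The image of $g''$ in $I$ has both properties, and is therefore zero. Thus $g'$ lifts $\phi_\xi$. This proves the claim, and with it (2).

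The $B$-translates of the $\phi_\xi$ include all functions that are constant on a ball in $E$ and zero outside it. They span $I$, so (3) follows from \eqref{eqExt}. Finally, $B\backslash G$ is covered by the open cell and its translate by $w$. Hence $\Ind_B^G\sigma_a=I+wI$, which gives (4).
\end{proof}

\begin{rmk}
For $k\le1$ the space $\mathcal H^1$ is dual to the cusp forms of weight $2-k$. In these weights the proof applies to the eigenvalues $a$ with $\mathcal H^1_a=0$. For the others we obtain only Proposition \ref{propPrincipal}.
\end{rmk}

\section{Arithmetic corollaries}\label{secArith}
From now on we are in the modular case, with $\fl=\ell$. A Dirichlet character of $p$-power conductor defines, through the determinant, a locally constant function on $X_K$ for small $K$. Multiplication by this function twists Hecke eigenvalues by the character. It preserves $M_k^{\ext}$ and the property of having finite slope. Every $n(\ZZ_p)$-invariant overconvergent form is a sum of such twists of forms of level $\Gamma_1(Np^m)$. Hence Buzzard's theorem (\cite{Buz03}, and \cite[Theorem 3.1]{Kas06} for generalized eigenforms) reads
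\begin{equation}\label{eqBuzzard}
(M_k^\dagger)^{\fs}\subset M_k^{\ext}.
\end{equation}

\begin{cor}\label{corConverse}
Theorems \ref{thmIntroConverse} and \ref{thmIntroStructure} hold.
\end{cor}

\begin{proof}
No eigenvalue is exceptional in the modular case. Let $f\in M_k^\dagger$ be a generalized eigenvector with eigenvalue $a$. If $f$ extends, then by Lemma \ref{lemUnique} its extension is a generalized eigenvector too. So $f\in M_a^{\ext}$, and Theorem \ref{thmMain}(3) gives the required expression. The converse follows from \eqref{eqBuzzard}, since $M_k^{\ext}$ is stable under $B$ and contains $M_k$.

In fixed level, the generalized eigenspaces of the compact operator $U_p$ for non-zero eigenvalues are finite-dimensional. So $T_\ell$ acts locally finitely on $(M_k^\dagger)^{\fs}$, and \eqref{eqBuzzard} gives $(M_k^\dagger)^{\fs}=\bigoplus_a(M_a^{\ext})^{\fs}$. Summing parts (1) and (2) of Theorem \ref{thmMain} over $a$ gives the exact sequence of Theorem \ref{thmIntroStructure}. By part (4), $M_k^{\sss,\mathrm{fin}}$ is the representation of $G$ generated by $M_k$ and $(M_k^\dagger)^{\fs}$, which is independent of $\ell$.
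\end{proof}

\begin{cor}\label{corGalois}
Let $k\ge2$. A system of eigenvalues $\lambda:\TT\to C$ occurs in $M_k^{\sss}$ if and only if it occurs in $M_k$ or in $(M_k^\dagger)^{\fs}$. In that case $\lambda$ has an associated representation $\rho_\lambda:\Gal_\QQ\to\GL_2(\overline\QQ_p)$, which is de Rham or trianguline at $p$.
\end{cor}

\begin{proof}
One direction is \eqref{eqBuzzard}. For the other, let $s\in M_k^{\sss}$ be a non-classical eigenform, with $T_\ell$-eigenvalue $a$. Its image in $\Ind_B^G\sigma_a$ is non-zero, so $\lambda$ occurs in $\sigma_a$. By Theorem \ref{thmMain}(2), it occurs in a quotient of $(M_a^{\ext})^{\fs}$. By Theorem \ref{thmFinite}, $\TT$ acts locally finitely on this space, so $\lambda$ occurs in the space itself.

The representations attached to classical forms are de Rham at $p$. Those attached to forms of finite slope are trianguline at $p$ by \cite[Theorem 6.3]{Kis03} and \cite{Colm08}.
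\end{proof}

For the converse in Theorem \ref{thmIntroGalois} we consider the following hypothesis on an odd representation $\rho:\Gal_\QQ\to\GL_2(\overline\QQ_p)$ that is unramified at almost all primes. Here $\bar\varepsilon$ is the mod $p$ cyclotomic character.
\begin{enumerate}
\item[(H)] The prime $p$ is odd, $\bar\rho$ is absolutely irreducible on $\Gal_{\QQ(\zeta_p)}$, and $\bar\rho|_{\Gal_{\QQ_p}}$ is not a twist of $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ or of $\left(\begin{smallmatrix}1&*\\0&\bar\varepsilon\end{smallmatrix}\right)$, where $*$ may be zero.
\end{enumerate}
This direction is a combination of known results.

\begin{prop}\label{propGaloisConverse}
Let $f\in M_k^\dagger$ be a $\TT$-eigenform with eigenvalues in $\overline\QQ_p$. Assume that $k\ge2$ and that $\rho_f$ is irreducible.
\begin{enumerate}
\item If $\rho_f$ is de Rham at $p$, then $f$ extends over the supersingular locus.
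\item If $\rho_f$ is trianguline at $p$ and satisfies \textup{(H)}, then in some tame level there is an overconvergent eigenform of weight $k$ with representation $\rho_f$ that extends over the supersingular locus.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), $f$ is classical by \cite[Theorem 1.1]{Jia23}; see also \cite{Pan22}, \cite{Pan26}.

In case (2), Emerton's theorem \cite[Theorem 1.2.4]{Eme11} gives $\rho_f\cong\rho_g\otimes\chi$, for a character $\chi$ and a cuspidal overconvergent eigenform $g$ of finite slope. Let $u$ be the derivative at $1$ of the weight character of $g$, and let $c$ be the Hodge--Tate--Sen weight of $\chi$. The Hodge--Tate--Sen weights of $\rho_f$ and of $\rho_g$ are $\{0,k-1\}$ and $\{0,u-1\}$ \cite{Pan22}. So $(c,u)$ is $(0,k)$ or $(k-1,2-k)$.

In the second case we replace $g$ by $\theta^{k-1}g$. By \cite{Col96}, \cite{Col97} this is a non-zero overconvergent eigenform of weight $k$ and finite slope, and its representation is a twist of $\rho_g$. So we may assume that $g$ has weight $k$, with some nebentypus, and that $c=0$. Then $\chi$ has finite order. Twisting by the prime-to-$p$ part of $\chi$ raises the tame level and preserves finite slope. Twisting by the $p$-part, in the sense explained at the start of this section, also preserves finite slope. The resulting form extends by \eqref{eqBuzzard}.
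\end{proof}

We end with the consequences of Theorem \ref{thmFinite} in tame level. For $v<p/(p+1)$, the canonical subgroup identifies $X(v)$ with an open subset of the curve of level $\Gamma_0(p)$.

\begin{cor}\label{corRadius}
Let $f=\sum a_nq^n$ be a generalized eigenvector of $T_\ell$.
\begin{enumerate}
\item Suppose that $f\in H^0(X(v),\omega^\kappa)$ for some $p$-adic weight $\kappa$ and some $v>0$. Then $f$ lies in a finite-dimensional space stable under $\TT$ and $U_p$. In particular the series $\sum_{i\ge0}a_{np^i}Y^i$ are rational functions, with a denominator independent of $n$.
\item Suppose that $f\in H^0(X(v),\omega^k)$ with $k\in\ZZ$ and $1/(p+1)\le v<p/(p+1)$. Then $f$ has finite slope. Hence it converges on $X(v')$ for every $v'<p/(p+1)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) we may shrink $v$. In both cases $U_p$ then acts on the space of sections over $X(v)$ and commutes with $T_\ell$. The form $f$ lies in the kernel $V$ of some $(T_\ell-a)^m$. This kernel is stable under $\TT$ and $U_p$, and is finite-dimensional by Theorem \ref{thmFinite}. So the characteristic polynomial of $U_p$ on $V$ kills $f$, which gives a linear recurrence for each sequence $(a_{np^i})_i$. This proves (1).

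In (2), $U_p$ is injective on $H^0(X(v),\omega^k)$. We recall the argument, from \cite{BC06} and \cite[Proposition 3.1.1]{Ye20}. If $U_pg=0$, then by analytic continuation this identity also holds at the pairs $(\mathcal E,\mathcal C)$ in which the elliptic curve $\mathcal E$ has no canonical subgroup and $\mathcal C$ is any subgroup of order $p$. The $p+1$ quotients $\mathcal E/\mathcal C$ all lie at radius $1/(p+1)$. Let $x_{\mathcal C}$ be the pullback to $\mathcal E$ of $g(\mathcal E/\mathcal C)$. Then $\sum_{\mathcal C'\ne\mathcal C}x_{\mathcal C'}=0$ for every $\mathcal C$, so all $x_{\mathcal C}$ vanish. Thus $g$ vanishes at radius $1/(p+1)$, and $g=0$.

It follows that $U_p$ is invertible on $V$, so $f$ has finite slope. The last assertion follows from \cite[Theorem 3.1]{Kas06}.
\end{proof}

\begin{rmk}
The bound $1/(p+1)$ cannot be lowered. The $p$-depletion $\sum_{p\nmid n}a_nq^n$ of a classical eigenform of level $N$ is killed by $U_p$, and it converges on $X(v)$ for every $v<1/(p+1)$.
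\end{rmk}

\end{document}
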